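\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Alt}{{\mathfrak A}}
\newcommand{\Sy}{{\mathfrak S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}

\title{Uniform complements on quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of results}

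Complements are due to Shokurov \cite{Sh}, \cite{Sh1}. An
{\it $N$-complement} of a singularity $(X,P)$ is a boundary $B$ such that
$K_X+B$ is log canonical and $N(K_X+B)\sim 0$ near $P$. If one also asks $P$
to be a center of log canonical singularities, then the least possible $N$
measures how complicated the singularity is. For two-dimensional quotient
singularities of types $A$, $D$, $E_6$, $E_7$, $E_8$ it equals $1,2,3,4,6$.
Birkar \cite{Bi} proved that log terminal singularities of a fixed dimension
have complements of bounded index. His bound has to grow at least doubly
exponentially with the dimension, as cones over the Fano varieties of
Totaro and Wang \cite{TW} show. Bounds independent of the dimension are known
for singularities of small coregularity \cite{FFMP}.

Markushevich and Prokhorov \cite{MP} related this theory, for quotients
$\CC^n/G$, to the semiinvariants of $G$ of small degree. They classified the
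exceptional quotients of dimension $3$, and Cheltsov and Shramov \cite{CS1},
\cite{CS2} carried the classification up to dimension $7$. In arbitrary
dimension, Thompson \cite{Th} conjectured that every finite subgroup of
$GL_n(\CC)$ has a semiinvariant of degree at most $Cn$, where $C$ is an
absolute constant. Tiep \cite{Ti} proved this with $C=1184036$. These results
do not control the singularities of the semiinvariant. To give a complement
centered at the origin, a form must have the largest log canonical threshold
that its degree allows.

Our main result is that the complements of quotient singularities are bounded
in all dimensions at once.

\begin{theorem}\label{main}
Let $N=2^{16}$. For every $n$ and every finite group $G\subset GL_n(\CC)$
there is a form $f$ of degree $Nn$ such that
$$
f\circ g=(\det g)^Nf\quad\text{for all } g\in G,\qquad \lct(f)=1/N .
$$
Consequently, every quotient singularity $(X,P)$, of any dimension, has a
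$2^{16}$-complement for which $P$ is a center of log canonical singularities.
\end{theorem}

The mere existence of $f$ implies Thompson's conjecture. We do not expect
$2^{16}$ to be optimal; the only lower bound we know is $6$. For primitive
groups of large degree we do find the best index.

\begin{theorem}\label{large}
There is an $n_0$ such that the following holds for every finite primitive
group $G\subset GL_n(\CC)$ with $n\ge n_0$.

{\rm (i)} A form $f$ as in Theorem \ref{main} exists for $N=2$.

{\rm (ii)} If $G$ has no composition factor $\Alt_m$ with $m>n/\log^2n$, then
$f$ exists for $N=1$, and can be chosen so that $\{f=0\}\subset\PP^{n-1}$ is a
Calabi--Yau hypersurface with canonical singularities.
\end{theorem}

The group $\Sy_{n+1}$ shows that $N=1$ is impossible in (i). It follows from
Theorem \ref{large} that a single finite list of collineation groups is
responsible, in all dimensions, for the quotient singularities which have no
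$2$-complement (Corollary \ref{finite-list}).

Section \ref{s-1} fixes the notation and reduces the problem to primitive
groups. Section \ref{s-2} gives three constructions of complements. The
principal one, Theorem \ref{criterion}, bounds the singularities of a general
semiinvariant in terms of the character of $G$ alone. In Section \ref{s-3} we
show that one of the three constructions always applies. The classification of
finite simple groups is used only there.

\section{Basics on complements}\label{s-1}

For singularities of pairs we follow \cite{Ko}. All logarithms are natural.

\subsection{}\label{notation}
Let $V$ be a complex vector space of dimension $n$, let $\PP$ be the space of
lines in $V$, and let $S_D$ be the space of forms of degree $D$ on $V$. For a
finite group $G\subset GL(V)$ we denote by $\Gamma$ its image in $PGL(V)$.

Let $E$ be a prime divisor over $\PP$. We write $A(E)=1+a(E,\PP,0)$ for its
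log discrepancy. For $f\in S_D$ put $v_E(f)=\operatorname{ord}_E(f/l^D)\ge0$,
where $l$ is a linear form not vanishing identically on the center of $E$.
For a subspace $0\neq W\subset S_D$ put $v_E(W)=\min_{f\in W}v_E(f)$.

Fix a log resolution of the base ideal of the linear system $|W|$. By
Bertini's theorem, the pullback of a general $H\in|W|$ is
\begin{equation}\label{bertini}
M+\sum v_{E_i}(W)E_i ,
\end{equation}
where the $E_i$ do not depend on $H$ and include all the exceptional divisors,
$M$ is smooth, and $M+\sum E_i$ has simple normal crossings. Hence, if
$v_E(W)<NA(E)$ for all $E$ and some integer $N\ge1$, then $(\PP,\frac1NH)$ is
purely log terminal.

\begin{definition}\label{def}
An {\it $N$-complement of $G$} is a nonzero form $f\in S_{Nn}$ such that
$f\circ g=(\det g)^Nf$ for all $g\in G$, and $(V,\frac1N\dv f)$ is log
canonical.
\end{definition}

The first condition holds automatically for scalar matrices. So the notion
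depends only on $\Gamma$, and we also speak of complements of $\Gamma$. The
product of an $N$-complement and an $N'$-complement is an $(N+N')$-complement.
If $n=1$, then $x^N$ is an $N$-complement.

\begin{lemma}\label{cone}
{\rm (i)} Let $n\ge2$, and let $H\subset\PP$ be defined by $f\in S_{Nn}$. Then
$(V,\frac1N\dv f)$ is log canonical if and only if $(\PP,\frac1NH)$ is.

{\rm (ii)} If $f$ is an $N$-complement of $G$, then $\lct(f)=1/N$, and
$X=V/G$ has an $N$-complement for which the image of $0$ is a center of log
canonical singularities.
\end{lemma}

\begin{proof}
The blow-up of $0\in V$ is a line bundle over $\PP$. On it, the crepant
pullback of $\frac1N\dv f$ is the zero section, with coefficient $1$, plus the
preimage of $\frac1NH$. This gives (i), and shows that the zero section has
discrepancy $-1$.

In (ii), the form $(dx_1\wedge\dots\wedge dx_n)^{\otimes N}/f$ is
$G$-invariant. So it is the pullback of a rational $N$-canonical form $\omega$
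under $\pi\colon V\to X$. Put $B=-\frac1N\dv\omega$. Then $N(K_X+B)\sim0$, and
$\pi^*B$ is the sum of $\frac1N\dv f$ and the ramification divisor. Thus
$B\ge0$ and $\pi^*(K_X+B)=K_V+\frac1N\dv f$. Corresponding log discrepancies
over $V$ and over $X$ differ by a positive factor \cite[proof of 3.16]{Ko},
whence (ii).
\end{proof}

The {\it primitive constituents} of $G$ are obtained by repeating two steps as
long as possible. If $V=V_1\oplus V_2$ with $V_i$ invariant and nonzero, pass
to the images of $G$ in $GL(V_1)$ and $GL(V_2)$. If $G$ permutes transitively
the summands of $V=V_1\oplus\dots\oplus V_k$, $k\ge2$, pass to the image in
$GL(V_1)$ of the stabilizer of $V_1$. Any sequence of choices will do.

\begin{lemma}\label{reduction}
Let $N$ be even. If all the primitive constituents of $G$ have
$N$-complements, then so does $G$.
\end{lemma}

\begin{proof}
For the first step take $f(x_1+x_2)=f_1(x_1)f_2(x_2)$. For the second, write
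$V_i=g_iV_1$ and take $f(\sum g_ix_i)=\prod f_1(x_i)$, where $x_i\in V_1$. If
$gg_i=g_{\sigma(i)}h_i$ with $h_i$ stabilizing $V_1$, then
$\det g=\pm\prod\det(h_i|_{V_1})$, so $f\circ g=(\det g)^Nf$. In both cases
$(V,\frac1N\dv f)$ is a product of log canonical pairs.
\end{proof}

From now on $n\ge2$. The next inequality is well known in the theory of
K-stability, cf.\ \cite{FO}. We include the short proof.

\begin{lemma}\label{wronskian}
Let $E$ be a prime divisor over $\PP$ and $f_1,\dots,f_s$ a basis of $S_D$.
Then $\sum v_E(f_i)\le sDA(E)/n$.
\end{lemma}

\begin{proof}
View the $f_i$ as polynomials in the coordinates $x_1,\dots,x_{n-1}$ of an
affine chart meeting the center of $E$. The Wronskian
$\det(\partial_x^\alpha f_i)_{|\alpha|\le D}$ is a nonzero constant. Take local
coordinates $y$ at a general point of $E=\{y_1=0\}$, and let
$J=\det(\partial x/\partial y)$, so that $\operatorname{ord}_EJ=A(E)-1$.

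The matrix expressing the $\partial_y^\alpha$ through the $\partial_x^\alpha$ is
block triangular, and its diagonal blocks are the symmetric powers of the
Jacobian matrix. Therefore $\det(\partial_y^\alpha f_i)$ is a nonzero constant
times $J^e$, where $e=\sum_{|\alpha|\le D}\alpha_1=sD/n$. Since
$\operatorname{ord}_E\partial_y^\alpha f_i\ge v_E(f_i)-\alpha_1$, we get
$e(A(E)-1)\ge\sum v_E(f_i)-e$.
\end{proof}

\begin{lemma}\label{center}
Let $0\ne W\subset S_{Nn}$ consist of $G$-invariants. Assume that
$(\PP,\frac1NH)$ is not log canonical for general $H\in|W|$. Then there is a
$G$-invariant irreducible subvariety $Z\subset\PP$ such that every member of
$|W|$ has multiplicity $>N$ at every point of $Z$.
\end{lemma}

\begin{proof}
Let $c<1/N$ be the log canonical threshold of a general $H$, and let $Z$ be a
minimal center of log canonical singularities of $(\PP,cH)$. Distinct
translates of $Z$ are disjoint. By equivariant tie breaking
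\cite[Lemma 2.8]{CS1}, their union is the whole locus of log canonical
singularities of some pair $(\PP,\Delta)$, with $\Delta\ge0$ and $\deg\Delta$
arbitrarily close to $cNn<n$. Then $-(K_\PP+\Delta)$ is ample, and this locus is
connected by the Koll\'ar--Shokurov theorem. So $Z$ is invariant.

As $c<1$, formula (\ref{bertini}) shows that $Z$ lies in the center of some
$E_i$ with $A(E_i)=c\,v_{E_i}(W)$. Thus every member of $|W|$ has log canonical
threshold $\le c$ at each point of $Z$. Its multiplicity there is at least
$1/c$ by \cite[8.10]{Ko}.
\end{proof}

\section{Complements on quotients $\CC^n/G$}\label{s-2}

The first construction is Thompson's \cite{Th}. We only have to observe that
his semiinvariant is a complement.

\begin{proposition}\label{coprime}
If a prime $p$ does not divide $|\Gamma|$, then $\Gamma$ has a
$(p-1)$-complement.
\end{proposition}

\begin{proof}
The Sylow $p$-subgroup of the preimage of $\Gamma$ in $SL(V)$ is central, and
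so is a direct factor. Hence we may assume that $p\nmid|G|$ and
$G\subset SL_n(R)$, where $R$ is the localization of a ring of algebraic
integers at a prime over $p$. Let $k$ be the residue field.

The part of degree $(p-1)n$ of $k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$ is the
line spanned by $\mu=(x_1\cdots x_n)^{p-1}$, and $SL_n$ acts trivially on it.
Put $f=|G|^{-1}\sum_g\mu\circ g$. Then $\mu$ has coefficient $1$ in the
reduction $\bar f$. It is the only monomial of its degree with all exponents
$\equiv-1\bmod p$, so $\bar f$ defines a Frobenius splitting of
${\mathbb A}^n_k$. Thus $({\mathbb A}^n_k,\frac1{p-1}\dv\bar f)$ is $F$-pure, and
hence log canonical \cite[Theorem 3.3]{HW}.

Over any perfect field, the log canonical threshold of a hypersurface
$Y\subset{\mathbb A}^n$ equals $\inf_j\operatorname{codim}(Y_j)/(j+1)$, where
$Y_j\subset{\mathbb A}^{n(j+1)}$ is its scheme of $j$-jets
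\cite[Theorem B]{Z}. The jet schemes of $\{f=0\}$ are given by homogeneous
equations over $R$, so their dimension cannot decrease under reduction.
Therefore $\lct(f)\ge\lct(\bar f)\ge1/(p-1)$.
\end{proof}

\subsection{}\label{delta}
The order of $\Gamma$ may be divisible by all small primes, so we need a
different idea. Fix a $G$-invariant Hermitian form. For $g\in\Gamma$,
represented by a unitary matrix, put
$$
\delta(g)=1-|\tr g|^2/n^2 .
$$
The function $1-\delta$ is multiplicative under tensor products. Also,
$2n^2\delta(g)$ is the squared Hilbert--Schmidt norm of
$\operatorname{Ad}g-1$ on $\operatorname{End}V$. Hence
\begin{equation}\label{delta-prop}
\delta(g_1\otimes g_2)\ge\max\{\delta(g_1),\delta(g_2)\},\qquad
\delta([g,h])\le4\delta(g).
\end{equation}
For an integer $d\ge1$ put
$$
\epsilon_d(\Gamma)=\sum_{1\ne g\in\Gamma}
\Bigl(1+\frac d{2n}\Bigr)^{-n\delta(g)/4}.
$$

The plan is as follows. When $\epsilon_d(\Gamma)$ is small, the forms of degree
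$d$ nearly separate the points of $\Gamma$-orbits, in the sense of Lemma
\ref{rank}. Lemma \ref{wronskian} turns this global statement into a statement
at each valuation. The trace pairing then produces a semiinvariant with small
valuation. A related doubling of degrees, over the field of invariants rather
than a valuation ring, occurs in \cite{BD}.

Let $\gamma=|\Gamma|$ and $s=\dim S_{2d}$, and let $g_1,\dots,g_\gamma\in G$
represent the elements of $\Gamma$.

\begin{lemma}\label{rank}
The linear map
$$
\Phi\colon S_d\otimes S_d\longrightarrow S_{2d}^{\oplus\gamma},\qquad
a\otimes b\longmapsto\bigl((a\circ g_i)\,b\bigr)_{i},
$$
has rank at least $\gamma s/(1+\epsilon_d(\Gamma))$.
\end{lemma}

\begin{proof}
Identify forms with symmetric tensors over $V^*$. Multiplication becomes the
orthogonal projection $\Pi$ of $(V^*)^{\otimes2d}$ onto $S_{2d}$. For a unitary
operator $g$ on $V^*$, let $T_g$ be the operator
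$\Pi\circ(g^{\otimes d}\otimes1^{\otimes d})$ on $S_{2d}$, and put
$\theta(g)=\tr(T_g^*T_g)/s$. The diagonal blocks of $\Phi\Phi^*$ are identities.
Up to factors of modulus $1$, each row of blocks consists of the $T_g$,
$g\in\Gamma$. By the Cauchy--Schwarz inequality,
$$
\rk\Phi\ \ge\ \frac{(\tr\Phi\Phi^*)^2}{\tr\bigl((\Phi\Phi^*)^2\bigr)}
=\frac{\gamma s}{1+\sum_{g\ne1}\theta(g)} .
$$
So it suffices to prove that $\theta(g)\le(1+\tau)^{-n\delta(g)/4}$, where
$\tau=d/(2n)$.

Let $x$ be a uniformly distributed unit vector in $V^*$, and put
$r=|\langle gx,x\rangle|^2$. By Schur's lemma, the mean of the orthogonal
projection onto $x^{\otimes2d}$ is $s^{-1}\operatorname{id}_{S_{2d}}$. Hence
$$
\theta(g)={\mathbb E}\,\bigl\|\Pi\bigl((gx)^{\otimes d}\otimes
x^{\otimes d}\bigr)\bigr\|^2
={\mathbb E}\,\binom{2d}{d}^{-1}\sum_{i=0}^d\binom di^2r^i .
$$
The sum is the $d$-th elementary symmetric function of $d$ copies of $r$ and
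$d$ copies of $1$. Maclaurin's inequality gives
\begin{equation}\label{theta}
\theta(g)\le{\mathbb E}\Bigl(\frac{1+r}2\Bigr)^d\le
{\mathbb E}\,e^{-d(1-r)/2}.
\end{equation}

Take an orthonormal basis of eigenvectors of $g$, with eigenvalues
$\lambda_j$, and put $p_j=|x_j|^2$. The mean of $|\lambda_j-\lambda_k|^2$ over
all pairs $j\ne k$ is $2n\delta(g)/(n-1)$. So there is a set $Q$ of
$\lfloor n/2\rfloor$ disjoint pairs with
$\sum_Q|\lambda_j-\lambda_k|^2\ge n\delta(g)$. We have
$$
1-r=\sum_jp_j\,|\lambda_j-\langle gx,x\rangle|^2\ \ge\
h(p):=\frac12\sum_{Q}\min(p_j,p_k)\,|\lambda_j-\lambda_k|^2 .
$$

Let $\xi_1,\dots,\xi_n$ be independent exponential variables of mean $1$. Their
sum $\rho$ has mean $n$. The vector $\xi/\rho$ is independent of $\rho$ and is
distributed as $p$. Since $h$ is homogeneous of degree $1$, Jensen's inequality
in $\rho$ gives ${\mathbb E}\,e^{-dh(p)/2}\le{\mathbb E}\,e^{-\tau h(\xi)}$. The
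variables $\min(\xi_j,\xi_k)$, $\{j,k\}\in Q$, are independent and exponential
of mean $1/2$. Thus (\ref{theta}) yields
$$
\theta(g)\le\prod_Q\Bigl(1+\frac\tau4|\lambda_j-\lambda_k|^2\Bigr)^{-1}
\le(1+\tau)^{-n\delta(g)/4},
$$
because $1+\tau y\ge(1+\tau)^y$ for $0\le y\le1$.
\end{proof}

\begin{theorem}\label{criterion}
Assume that $\epsilon_d(\Gamma)<1/3$. Let $D\ge2d$, and let
$\chi\colon G\to\CC^*$ be a character with $\chi(z)=z^D$ for all scalars
$z\in G$. Then the space
$$
W=\{f\in S_D\mid f\circ g=\chi(g)f\ \text{ for all } g\in G\}
$$
is nonzero, and $v_E(W)<\frac{8d}nA(E)$ for every prime divisor $E$ over $\PP$.
In particular, $G$ has an $N$-complement for every integer $N\ge8d/n$.
\end{theorem}

\begin{proof}
Let $\OO\subset\CC(\PP)$ be the valuation ring of $E$, with uniformizer $t$, and
put $\lambda=4dA(E)/n$. Choose a linear form $l$ such that no $l\circ g$,
$g\in G$, vanishes identically on the center of $E$. Let
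$\Lambda\subset\OO^\gamma$ be the submodule generated by the vectors
$$
[a]=\bigl((a\circ g_i)/l^d\bigr)_i,\qquad a\in S_d .
$$
There is a basis $e_1,\dots,e_\gamma$ of $\OO^\gamma$ such that
$\Lambda=\bigoplus t^{\alpha_i}\OO e_i$, where $0\le\alpha_i\le\infty$ and
$t^\infty=0$. Let $I=\{i\mid\alpha_i\ge\lambda\}$. We claim that
\begin{equation}\label{half}
|I|<\gamma/2 .
\end{equation}

Let $\operatorname{pr}\colon\OO^\gamma\to\OO^I$ take the coefficients of the
$e_i$, $i\in I$. By Nakayama's lemma, there is a set $J$ of $|I|$ standard
coordinates such that $\operatorname{pr}$ is an isomorphism on the coordinate
submodule $\OO^J$. Let $C\subset S_{2d}$ be a vector space complement to
$\{f\mid v_E(f)\ge\lambda\}$. Lemma \ref{wronskian}, applied to a basis
compatible with this decomposition, gives $\dim C\ge s/2$.

Suppose that $w\in C^J\subset S_{2d}^{\oplus\gamma}$ lies in the image of
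$\Phi$. Then $w/l^{2d}\in\Lambda$, so all the coordinates of
$\operatorname{pr}(w/l^{2d})$ have valuation $\ge\lambda$. By the choice of $J$,
the same holds for the coordinates of $w$, and so $w=0$. Therefore, by Lemma
\ref{rank},
$$
|I|\,s/2\le\gamma s-\rk\Phi<\gamma s/4 ,
$$
which is (\ref{half}).

Now consider the bilinear form on $\OO^\gamma$ given by
$$
(y,z)=\sum_i\chi(g_i)^{-1}\Bigl(\frac{l\circ g_i}{l}\Bigr)^{D-2d}y_iz_i .
$$
Its coefficients are units, so it is nondegenerate modulo $t$. By
(\ref{half}), the span of the $e_i$, $i\notin I$, is too large to be totally
isotropic modulo $t$. Hence $(e_i,e_j)$ is a unit for some $i,j\notin I$, and
the form takes on $\Lambda$ a value of valuation
$\alpha_i+\alpha_j<2\lambda$. By bilinearity, $([a],[b])$ has valuation
$<2\lambda$ for some $a,b\in S_d$. But
$$
([a],[b])=f/l^D,\qquad\text{where}\quad
f=\sum_i\chi(g_i)^{-1}\,\bigl(ab\,l^{D-2d}\bigr)\circ g_i .
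$$
By the assumption on $\chi$, the summands do not depend on the choice of the
representatives $g_i$. So $f\in W$ and $v_E(f)<2\lambda$, as required.

For the last assertion take $D=Nn$ and $\chi=\det^N$, and apply \ref{notation}
and Lemma \ref{cone}.
\end{proof}

Theorem \ref{criterion} is too weak for the {\it standard} representation
$\{y\in\CC^m\mid\sum y_i=0\}$ of $\Sy_m$, and for its tensor products with small
representations. The third construction deals with these.

\begin{proposition}\label{fermat}
Let $V=V'\otimes U$, where $V'$ is the tensor product of the standard
representations of the factors of $G'=\Sy_{m_1}\times\dots\times\Sy_{m_r}$,
$m_j\ge3$. Let $\Gamma_U\subset PGL(U)$ be a finite irreducible group; the case
$\dim U=1$ is allowed. If $N$ is even and $|\Gamma_U|\le Nn$, then the image of
$G'\times\Gamma_U$ in $PGL(V)$ has an $N$-complement.
\end{proposition}

\begin{proof}
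Let $G_U$ be the preimage of $\Gamma_U$ in $SL(U)$. Put $D=Nn$, and let
$W\subset S_D$ be the space of invariants of $G'\times G_U$. This group has
determinants $\pm1$ on $V$, and $N\ge2$ is even. So, by Lemmas \ref{cone} and
\ref{center}, it suffices to find for each invariant irreducible subvariety
$Z\subset\PP$ a form $F\in W$ of multiplicity $\le2$ at some point of $Z$. (The
case $Z=\PP$ shows that $W\ne0$.)

The squares of the coordinates $y_i$ are linearly independent on a standard
representation. Indeed, a relation $\sum c_iy_i^2=0$ gives $c_i+c_j=0$ for all
$i\neq j$. Taking tensor products of coordinates, we get linear forms
$l_\omega$ on $V'$ which are permuted by $G'$, span the dual space, and have
linearly independent squares. For $x\in V$ put
$x_\omega=(l_\omega\otimes1)(x)\in U$.

Let $x$ represent a general point of $Z$, and choose $\omega_0$ with
$z:=x_{\omega_0}\ne0$. The image of $Z$ in $\PP(U)$ under
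$l_{\omega_0}\otimes1$ is irreducible and $\Gamma_U$-invariant. So it lies in no
finite union of proper linear subspaces, and therefore the stabilizer of $[z]$
in $\Gamma_U$ is trivial.

As $D\ge|\Gamma_U|$, some product of $D$ linear forms on $U$ vanishes at all
points of the orbit of $[z]$ except $[z]$. The scalars in $G_U$ act trivially in
degree $D$. Averaging over $G_U$, we obtain an invariant $f$ of degree $D$ with
$f(z)\ne0$.

Put $F(x)=\sum_\omega f(x_\omega)$; then $F\in W$. For $y\in V'$, the second
derivative of $F$ at our point $x$ in the direction $y\otimes z$ is
$$
\sum_\omega l_\omega(y)^2\,(\partial_z^2f)(x_\omega).
$$
The coefficient of $l_{\omega_0}(y)^2$ is $D(D-1)f(z)\neq0$. So this derivative
is nonzero for some $y$, and $F$ has multiplicity $\le2$ at $x$.
\end{proof}

\section{Primitive groups}\label{s-3}

We need two consequences of the classification of finite simple groups. The
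first is due to Gluck and Magaard; the small cases are covered by \cite{At}.

\begin{theorem}[\cite{Gl}, \cite{GM}; see {\cite[Sect.~2]{GT}}]\label{gluck}
Let $\chi$ be an irreducible character of degree $>1$ of a finite group $L$,
and let $g\in L$ be noncentral.

{\rm (i)} If $L$ is quasisimple and $L/Z(L)$ is not $\Alt_m$ with $m\ge9$, then
$|\chi(g)|\le\frac{19}{20}\chi(1)$.

{\rm (ii)} If $L$ is $\Alt_m$ or $\Sy_m$ with $m\ge9$, and $g$ has $c$ cycles,
counting fixed points, then $|\chi(g)|\le(\frac12+\frac c{2m})\chi(1)$.
\end{theorem}

The second is a bound on orders. Put
$$
\psi(n)=3\log^2n+5\log n .
$$

\begin{lemma}\label{orders}
Let a nonabelian finite simple group $T$ have an irreducible projective
representation of degree $n>1$, which is not a linear representation of
$\Alt_m$ with $m\ge9$. Then $\log|\Aut T|\le\psi(n)$.
\end{lemma}

\begin{proof}
For groups of Lie type we compare their orders with the Landazuri--Seitz lower
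bounds for $n$; both are tabulated in \cite[Sect.~5.1, 5.3]{KL}. If $n\ge q^a$
and $|\Aut T|\le q^b$, it suffices to have $b\le5a+3a^2\log q$. Leaving aside
$PSL_3(2)$, $PSL_3(4)$, $PSU_4(2)$, $PSU_4(3)$, $Sp_6(2)$ and $\Omega_8^+(2)$,
we can take the following values, which satisfy this inequality.
$$
\begin{array}{l|c|c}
T&a&b\\ \hline
PSL_2(q),\ q\ge11&2/3&4\\
PSL_k(q),\ PSU_k(q),\ k\ge3&k-7/4&k^2\\
PSp_{2k}(q),\ k\ge2,\ q\text{ odd}&k-3/4&2k^2+k+1\\
\text{the remaining } Sp_{2k}(q),\ \Omega_{2k+1}(q),\ P\Omega^\pm_{2k}(q)
&k&2k^2+k+1
\end{array}
$$
For the exceptional groups of Lie type, the same tables give $n\ge8$ and
$|\Aut T|\le n^{11}$. This suffices, since $5+3\log8>11$.

A spin representation of $\Alt_m$, $m\ge9$, has
$n\ge2^{\lfloor(m-2)/2\rfloor}$ (see \cite{KT}). Hence
$\psi(n)\ge0.36(m-3)^2+1.7(m-3)\ge\log m!$.

There remain the six groups left aside, $PSL_2(q)$ with $q\le9$, $\Alt_7$, and
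the sporadic groups. For these the inequality is read off from \cite{At}. For
instance:
$$
\begin{array}{l|ccccc}
T&\Alt_5&PSU_4(3)&\Omega_8^+(2)&Suz&Co_1\\ \hline
\text{least }n&2&6&8&12&24\\
\log|\Aut T|\le&4.8&17.1&20.8&27.6&42.9\\
\psi(n)\ge&4.9&18.5&23.3&30.9&46.1
\end{array}
$$
\end{proof}

\begin{definition}
A finite group $\Gamma\subset PGL(V)$ is {\it $(\kappa,\eta)$-sparse} if
$\delta(g)\ge\eta$ for all $g\ne1$, and
$\#\{g\in\Gamma\mid\delta(g)\le x\}\le e^{\kappa x}$ for all $x\ge0$.
\end{definition}

This property passes to subgroups. By (\ref{delta-prop}), a tensor product of
$(\kappa_j,\eta_j)$-sparse groups is $(\sum\kappa_j,\min\eta_j)$-sparse. If
$\kappa<\beta\le\frac n4\log(1+\frac d{2n})$, then
\begin{equation}\label{sum}
\epsilon_d(\Gamma)\le\sum_{g\ne1}e^{-\beta\delta(g)}
\le\beta\int_\eta^\infty e^{(\kappa-\beta)x}dx
=\frac{\beta}{\beta-\kappa}\,e^{-(\beta-\kappa)\eta}.
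\end{equation}

We call $\Gamma$ {\it indecomposable} if it lies in no subgroup
$PGL(V_1)\times PGL(V_2)$ with $V=V_1\otimes V_2$ and $\dim V_i>1$. The case
division below is the usual one, cf.\ \cite{GT}, \cite{Ti}.

\begin{proposition}\label{types}
A finite primitive indecomposable group $\Gamma\subset PGL(V)$ is of one of the
following types.

{\rm (A)} $\log|\Gamma|\le\psi(n)$, and $\Gamma$ is
$(42\psi(n),\frac1{42})$-sparse.

{\rm (B)} $n\ge217$, $\log|\Gamma|\le2.3\sqrt n\log n$, and $\Gamma$ is
$(6\sqrt n\log n,\frac1{3\sqrt n})$-sparse.

{\rm (C)} $\Gamma$ is $\Alt_m$ or $\Sy_m$, $m=n+1\ge9$, in the standard
representation. It is $(m\log m,\frac2m)$-sparse.
\end{proposition}

\begin{proof}
Note that (A) holds as soon as $\log|\Gamma|\le\psi(n)$ and $\delta(g)\ge1/42$
for all $g\ne1$.

Let $G$ be the preimage of $\Gamma$ in $SL(V)$, and let $K\subset G$ be the
preimage of a minimal normal subgroup $\bar K$ of $\Gamma$. By primitivity and
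Clifford's theorem, $V$ is isotypic under $K$. The group $G$ preserves the
resulting tensor decomposition, so $K$ is irreducible.

\smallskip
{\it Case 1: $\bar K$ is an elementary abelian $p$-group.} The commutator
pairing on $\bar K$ is nondegenerate, so $n=p^a$ and $|\bar K|=n^2$.
Representatives of the elements of $\bar K$ form a basis of
$\operatorname{End}V$, on which $\Gamma$ acts monomially. An element
centralizing $\bar K$ multiplies this basis by a character of $\bar K$, and
therefore lies in $\bar K$. Thus $\Gamma/\bar K\subset Sp_{2a}(p)$, and
$\log|\Gamma|\le(2a^2+3a)\log p\le\psi(n)$.

If $1\ne g\in\bar K$, then $\tr g=0$. If $g\notin\bar K$, then
$|\tr g|^2=\tr\operatorname{Ad}g$ is at most the number of fixed points of $g$
in $\bar K$, hence at most $n^2/2$. So (A) holds.

\smallskip
In the remaining cases $\bar K=T^k$, with $T$ nonabelian simple. Then
$V=V_1\otimes\dots\otimes V_k$, where the $V_i$ are irreducible projective
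representations of $T$ of the same degree $n_1$, and $\Gamma$ permutes the
factors transitively. Let $\Gamma^0$ be the kernel of this permutation action.
By Schur's lemma, its image $\Gamma_i$ in $PGL(V_i)$ embeds in $\Aut T$. If
$g\notin\Gamma^0$, then $\tr g$ is a product of traces of unitary matrices of
size $n_1$, one for each cycle of the permutation. Hence
\begin{equation}\label{perm}
|\tr g|\le n_1^{k-1}\quad\text{and}\quad\delta(g)\ge3/4
\qquad\text{for } g\notin\Gamma^0 .
\end{equation}

{\it Case 2: $V_1$ is not a linear representation of $\Alt_m$, $m\ge9$.} By
Lemma \ref{orders}, $\log|\Gamma|\le k\psi(n_1)+\log k!\le\psi(n)$. Let
$1\ne g\in\Gamma_i$.

If $T$ is not $\Alt_m$ with $m\ge9$, take $h\in T$ with $[g,h]\ne1$. Theorem
\ref{gluck} (i) and (\ref{delta-prop}) give
$\delta(g)\ge\frac14(1-(19/20)^2)>1/42$.

If $V_i$ is a spin representation of $\Alt_m$, $m\geq 9$, take a $3$-cycle $h$
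with $[g,h]\ne1$. Then $[g,h]$ lies in a subgroup $\Alt_6$, whose preimage in
the double cover is $SL_2(9)$. The faithful irreducible characters of
$SL_2(9)$ satisfy $|\chi|\le\chi(1)/2$ outside the center. So
$\delta([g,h])\ge3/4$ and $\delta(g)\ge3/16$.

By (\ref{delta-prop}) and (\ref{perm}), $\Gamma$ is of type (A).

\smallskip
{\it Case 3: $k=1$, and $V$ is the standard representation of $\Alt_m$,
$m\ge9$.} A permutation moving $j$ points has trace $m-1-j$. So $\delta\ge j/m$
if $j<m$, and $\delta\ge(m-1)/m$ if $j=m$. There are at most $m^j$ permutations
moving at most $j$ points, and $m!\le m^{m-1}$. This gives (C).

\smallskip
{\it Case 4: $V_1$ is a linear representation of $\Alt_m$, $m\ge9$, and we are
not in Case 3.} By \cite{Ra}, a nonlinear irreducible character of $\Sy_m$ is
standard up to sign, or has degree at least $m(m-3)/2$. Therefore $n_1\ge m-1$
and $n\ge m(m-3)/4$. If $g\in\Gamma_i\subset\Sy_m$ has $m-j$ cycles, then Theorem
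\ref{gluck} (ii) gives
\begin{equation}\label{cycles}
\delta(g)\ge1-\Bigl(1-\frac j{2m}\Bigr)^2\ge\frac{3j}{4m}.
\end{equation}

Suppose that $n<217$. Then $m\le30$ and $k\le2$, and $\delta(g)\ge1/40$ for all
$1\ne g\in\Gamma$. If $k=1$, we use the inequality
$\log m!\le\psi(m(m-3)/4)$, valid for $9\le m\le30$. If $k=2$, then $m\le15$ and
$n\ge64$, and $\log(2\cdot15!^2)<57<\psi(64)$. So (A) holds.

Suppose that $n\ge217$. Then $m\le2.11\sqrt n$ and
$k\le\log n/\log8\le0.19\sqrt n$. The bound on the order in (B) follows from
$|\Gamma|\le m!^k\,k!\le n^{m+k}$. By (\ref{perm}) and (\ref{cycles}),
$\delta(g)\ge3/(4m)\ge1/(3\sqrt n)$ for $g\ne1$.

It remains to count the elements with $\delta\le x$. For $x\ge3/4$ the bound on
the order suffices. For $x<3/4$ these elements lie in $\Gamma^0$, and each of
their $k$ components is a product of at most $4mx/3$ transpositions. Since
$\binom m2+1\le(m-1)^2$, their number is at most
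$(m-1)^{8kmx/3}\le n^{8mx/3}\le n^{6\sqrt n\,x}$. So (B) holds.
\end{proof}

\subsection{}\label{decomp}
Let now $\Gamma\subset PGL(V)$ be any finite primitive group. If $\Gamma$ lies
in $PGL(V_1)\times PGL(V_2)$, then both its projections are finite and
primitive. By induction, $V=\bigotimes V_j$ and $\Gamma\subset\prod\Gamma_j$,
where the projections $\Gamma_j$ are as in Proposition \ref{types}.

Write $V=V'\otimes U$, where $V'$ is the product of the factors of type (C), of
dimensions $m_j-1$. Let $\Gamma_U$ be the product of the other $\Gamma_j$. Put
$w=\dim V'$ and $u=\dim U$. Thus $n=wu$, and $w=1$ or $w\ge8$.

The functions $\psi(x)$ and $\sqrt x\log x$ satisfy
$\varphi(x)+\varphi(y)\le\varphi(xy)$ for $x,y\ge1$. So does
$(x+1)\log(x+1)$ for $x,y\ge8$. Therefore
\begin{equation}\label{orderU}
\log|\Gamma_U|\le\psi(u)+2.3\sqrt u\log u,
\end{equation}
where the second term can be omitted if $u<217$. Moreover, $\Gamma$ is
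$(\kappa,\eta)$-sparse with
\begin{equation}\label{kappa}
\kappa=\Psi(u)+\sum m_j\log m_j,\qquad
\eta=\min\Bigl\{\frac1{42},\ \frac1{3\sqrt u},\ \min_j\frac2{m_j}\Bigr\},
\end{equation}
where $\Psi(u)=42\psi(u)+6\sqrt u\log u$. Here $m_j\le w+1$, and
\begin{equation}\label{standard}
\sum m_j\log m_j\le(w+1)\log(w+1)\le w\log w+\log(n+1)+1 .
\end{equation}

\subsection{Arbitrary dimension}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{cone} and \ref{reduction}, it suffices to find a
$2^{16}$-complement of a primitive group $G$ of degree $n\ge2$.

Assume first that $n<2^{15}$. By Feit and Thompson \cite{FT}, a finite linear
group of degree less than $(p-1)/2$ has a normal abelian Sylow $p$-subgroup. In
a primitive group such a subgroup is scalar. So no prime $p>2^{16}$ divides
$|\Gamma|$, and Proposition \ref{coprime} applies with the prime $p=2^{16}+1$.

Now let $n\ge2^{15}$. We use the notation of \ref{decomp}, and show that
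$\Gamma$ has an $N$-complement for every even $N\ge2^{16}$.

\smallskip
{\it Case 1: $\log w\ge1.5u$.} The function $\psi(u)-\log u-1.5u$ attains its
maximum over the positive integers at $u=13$, where it is less than
$10.6<\log2^{16}$. For $u\ge217$, the right hand side of (\ref{orderU}) is less
than $1.4u$. Thus, for every $u$,
$$
|\Gamma_U|\le2^{16}ue^{1.5u}\le2^{16}uw\le Nn,
$$
and Proposition \ref{fermat} applies.

\smallskip
{\it Case 2: $\log w<1.5u$.} The ratios $\Psi(n)/n$ and $\Psi(\sqrt n)/n$
decrease for $n\ge2^{15}$. At $n=2^{15}$ they are less than $0.83$ and $0.16$
respectively. If $w\le\sqrt n$, then (\ref{kappa}) and (\ref{standard}) give
$\kappa\le0.83n+0.03n$. If $w>\sqrt n$, then $u<\sqrt n$, and they give
$\kappa\le0.16n+1.5n+0.01n$. In both cases $\kappa\le1.7n$.

Since $2^{15}\le n<ue^{1.5u}$, we have $u\ge6$. If there are factors of type
(C), then $2n/m_j\ge2wu/(w+1)\ge16u/9$. It follows that $n\eta\ge32/3$.

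Take $d=2^{13}n$. Then $\frac n4\log(1+\frac d{2n})=\frac n4\log4097>2n$, so we
may use (\ref{sum}) with $\beta=2n$. We get
$$
\epsilon_d(\Gamma)\le\frac{2}{0.3}\,e^{-0.3n\eta}\le\frac{20}3e^{-3.2}<\frac13 .
$$
As $8d/n=2^{16}$, Theorem \ref{criterion} completes the proof.
\end{proof}

\subsection{Large dimension}
\begin{proof}[Proof of Theorem \ref{large}]
All the estimates below are uniform in $G$ as $n\to\infty$. Take
$d=\lfloor n/8\rfloor$. For large $n$ we may use (\ref{sum}) with $\beta=n/70$.
Hence $\epsilon_d(\Gamma)<1/3$, provided that
\begin{equation}\label{good}
\kappa\le n/140\qquad\text{and}\qquad n\eta\ge280 .
\end{equation}

Assume (\ref{good}), and apply Theorem \ref{criterion} with $D=n$ and
$\chi=\det$. By \ref{notation}, a general $f\in W$ defines a hypersurface $H$
such that $(\PP,H)$ is purely log terminal. So $f$ is a $1$-complement. By
adjunction, $H$ is normal and Kawamata log terminal, and $K_H\sim0$. Thus the
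singularities of $H$ are canonical.

Under the hypothesis of (ii), all $m_j\le n/\log^2n$. Also
$\sum\log m_j\le2\log n$. Hence $\kappa=o(n)$ and $n\eta\to\infty$, which gives
(\ref{good}) and proves (ii).

To prove (i), suppose first that $\log w\le u/200$. Then
$\kappa\le n/200+o(n)$. Moreover $u\to\infty$, because $n\le ue^{u/200}$, and so
$n\eta\to\infty$. Thus (\ref{good}) holds, and we take the square of a
$1$-complement. If $\log w>u/200$, then $u<200\log n$, and (\ref{orderU}) gives
$\log|\Gamma_U|=o(\log n)$. Hence $|\Gamma_U|\le2n$ for large $n$, and
Proposition \ref{fermat} applies with $N=2$.
\end{proof}

By Jordan's theorem, $PGL_n(\CC)$ has only finitely many conjugacy classes of
finite primitive subgroups. So Theorem \ref{large} and Lemma \ref{reduction}
give the following.

\begin{corollary}\label{finite-list}
There is a finite list of primitive collineation groups with the following
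property. Let $G\subset GL_n(\CC)$ be a finite group, where $n$ is arbitrary. If
no primitive constituent of $G$ has its collineation group on the list, then
$\CC^n/G$ has a $2$-complement for which the image of $0$ is a center of log
canonical singularities.
\end{corollary}

We can also determine, up to a finite set, the indices which serve all groups.

\begin{corollary}
Let ${\mathcal N}$ be the set of those $N$ for which every finite linear group
has an $N$-complement. Then ${\mathcal N}$ consists of even numbers $\ge6$, and
contains all sufficiently large even numbers.
\end{corollary}

\begin{proof}
If $N$ is odd, a semiinvariant of weight $\det^N$ of
$\Sy_{n+1}\subset GL_n(\CC)$ is divisible by the Vandermonde determinant, whose
degree exceeds $Nn$ for large $n$. The binary icosahedral group has no
nonconstant semiinvariants of degree $<12$, so $N\ge6$. Finally, $2^{16}+3$ is
also prime, so the proof of Theorem \ref{main} shows that ${\mathcal N}$ contains
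both $2^{16}$ and $2^{16}+2$. It is closed under addition.
\end{proof}

\begin{question}
Does every finite linear group have a $6$-complement?
\end{question}

By Corollary \ref{finite-list}, this is a question about finitely many groups.

\end{document}
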